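\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumitem}
\usepackage[unicode=true,bookmarks=false,colorlinks=false]{hyperref}
\allowdisplaybreaks

\newtheorem{thm}{Theorem}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}{Lemma}
\newtheorem{claim}{Claim}
\setenumerate[0]{label=(\roman*), ref=\roman*}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\heading}[1]{\vspace{2mm}\noindent{\bf #1}}

\begin{document}
\title{Super-exponentially long sequences with bounded gaps\\ and no long arithmetic progressions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
An increasing sequence of integers is \textit{nearly consecutive} if all of its gaps are $1$ or $2$. We construct nearly consecutive sequences of length $k^{\Omega(k)}$ with no $k$-term arithmetic progression, improving the bound $\Omega(2^k/k^2)$ of Fox and Schildkraut. When gaps up to a fixed $r\geq 3$ are allowed, we reach length $\exp(k^{r/2-o(1)})$. The same lower bound follows for the $r$-color van der Waerden number, for which the best previous bound had the form $k^{\Theta_r(k)}$.
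\end{abstract}

\section{Introduction}

For real $x\geq 1$, we write $[x]$ for the set of positive integers that are at most $x$. Logarithms are natural, and a $k$-AP is an arithmetic progression with $k$ terms and nonzero common difference.

An increasing sequence of integers has the {\it $r$-gap property} if successive terms never differ by more than $r$. For $r=2$, such a sequence is called {\it nearly consecutive}. The {\it gap number} $g(k;r)$ is one more than the greatest length of a $k$-AP-free sequence with the $r$-gap property.

Gap numbers are tied to the van der Waerden number $w(k;r)$, the least $N$ for which $[N]$ cannot be split into $r$ sets that are all $k$-AP-free. Rabung \cite{Rabung} showed that the finiteness of either family of numbers implies that of the other, and inequalities of Nathanson \cite{Nathanson} give
\begin{equation}\label{eq:nathanson}
g(k;r)/r\leq w(k;r)\leq g\big((k-1)r+1;\,2r-1\big).
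\end{equation}

Brown and Hare \cite{BH} showed that $g(k;2)$ grows at least exponentially. Alon and Zaks \cite{AZ} obtained $g(k;r)>r^{k-O_r(\sqrt k)}$, and Fox and Schildkraut \cite{FS} recently sharpened this to $g(k;r)=\Omega_r(r^k/k^2)$. For $r\geq 3$, more is known through \eqref{eq:nathanson}. Fox and Hunter \cite{FH} proved that $w(k;3)$ is super-exponential in $k$, and OpenAI \cite{OAI} then proved that $w(k;r)>k^{ck\lfloor\log_2r\rfloor}$ for all $r\geq 2$ and all large $k$, where $c=10^{-5}$. It follows that $g(k;r)\geq k^{\Omega(k)}$ for $r\geq 3$. However, \eqref{eq:nathanson} gives no information about $g(k;2)$, and to our knowledge no lower bound beyond $k^{O(k)}$ was known for any fixed $r$. We improve the known bounds for every fixed $r\geq 2$.

\begin{thm}\label{thm1}
For each integer $r\geq 2$ there is $c_r>0$ such that, for all sufficiently large $k$,
\[
g(k;r)\geq \exp\left(c_r\,k^{r/2}(\log k)^{2-r/2}\right).
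\]
In particular, $g(k;2)\geq k^{\Omega(k)}$, $g(k;3)\geq\exp(\Omega(k^{3/2}\sqrt{\log k}))$ and $g(k;4)\geq \exp(\Omega(k^2))$.
\end{thm}

The first inequality in \eqref{eq:nathanson} transfers this to colorings.

\begin{cor}\label{cor}
For each fixed $r\geq 2$, we have $w(k;r)\geq \exp\left(\Omega_r\big(k^{r/2}(\log k)^{2-r/2}\big)\right)$.
\end{cor}

For $r=2$, Corollary \ref{cor} recovers the bound of \cite{OAI} up to the constant in the exponent. For every fixed $r\geq 3$, it improves the lower bound on $\log w(k;r)$ by a power of $k$.

\section{Proof of Theorem \ref{thm1}}

Call a set of integers {\it $M$-separated} if any two of its elements differ by at least $M$. We will find $r-1$ sets, each $r$-separated, whose union meets every $k$-AP in a long interval. The union contains no $r$ consecutive integers, so its complement is the sequence we want.

We encode an integer by $D\approx\sqrt{k/\log k}$ residues, and call a progression tame if these residues vary polynomially along it. One separated set suffices to meet all progressions that are not tame. Summing the squares of the residues turns a tame progression into a polynomial progression of at most twice the degree, and divides the logarithm of the length of the ambient interval by about $D/2$. We then repeat with a new separated set. Once the interval has length $k^{O(k)}$, a sparse random modification of the last set deals with the tame progressions as well.

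Several of the ingredients come from OpenAI's two-coloring \cite{OAI}: the dilation $\lambda$, the cells that shrink near the point where residues wrap around, the local lemma coloring of labels with its two pattern counts, and the sparse modification indexed by cells and squared norms. Lemmas \ref{lem:dense} and \ref{lem:sparse} extend that argument from arithmetic to polynomial progressions, and we prove them in full. Dilation by a least common multiple was used earlier by Fox and Hunter \cite{FH}. The use of sums of squares is due to Behrend \cite{Behrend}, and its iteration with doubling degrees to Rankin \cite{Rankin}. Our main new step is to pass the tame progressions on to a fresh separated set. This avoids the union bound that confines \cite{OAI} to length $k^{O(k)}$, and it lets the construction be iterated. Lemma \ref{lem:sep} supplies the separation needed for gaps of size at most $r$.

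We use the local lemma in the following form. It is the general version \cite[Lemma 5.1.1]{AlSp} with weights $x_j=2\mathbb P(B_j)$.

\begin{lem}[Lov\'asz local lemma]\label{lem:lll}
Let $B_1,\dots,B_n$ be events, each determined by a specified nonempty subset of a family of independent random variables. Suppose that, for each $i$, the events sharing a variable with $B_i$ (including $B_i$ itself) have probabilities summing to at most $1/4$. Then with positive probability no $B_i$ occurs.
\end{lem}

We also use the Chernoff bound: if $X$ has mean $\mu$ and is a sum of independent random variables that each take values between $0$ and $a$, then
\begin{equation}\label{eq:chernoff}
\mathbb P(X<\mu/2\text{ or }X>2\mu)\leq 2e^{-\mu/(8a)}.
\end{equation}

\heading{Polynomial progressions.} Fix positive integers $s$ and $b$. Throughout, $k$ is sufficiently large in terms of all fixed quantities. Implied constants may depend on the fixed quantities, but not on $k$ or on the parameters $D$ and $Q$ introduced below. We write $\{x\}$ for the fractional part of $x$.

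Let $J=\{0,1,\dots,k-1\}$. An {\it $s$-progression} in a set $A\subseteq\Z$ is a function $f\colon J\to A$ that agrees with a real polynomial of degree at most $s$. We identify $f$ with this polynomial. We need two simple facts about polynomials.

\begin{lem}\label{lem:interp}
Let $j_0<\dots<j_s$ be elements of $J$, let $\Delta=\prod_{a<a'}(j_{a'}-j_a)$, and let $\Lambda_a(X)=\prod_{a'\neq a}(X-j_{a'})/(j_a-j_{a'})$. Then $\Delta\leq k^{s^2}$ and $\Delta\Lambda_a\in\Z[X]$ for each $a$. Moreover, if a polynomial $P$ of degree at most $s$ satisfies $|P(j_a)-P(j_0)|\leq\eta$ for each $a$, then $|P(j)-P(j_0)|\leq sk^s\eta$ for all $j\in J$.
\end{lem}
\begin{proof}
The first two assertions are immediate. For the last, Lagrange interpolation gives $P(j)-P(j_0)=\sum_{a=1}^s\Lambda_a(j)(P(j_a)-P(j_0))$, and $|\Lambda_a(j)|\leq k^s$ for $j\in J$.
\end{proof}

\begin{lem}\label{lem:patterns}
Partition $[0,1)$ into $n$ intervals. For a real polynomial $P$ of degree at most $s$, list the intervals containing $\{P(0)\},\dots,\{P(k-1)\}$ in order. The number of lists that arise is at most $(nk)^{O(1)}$.
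\end{lem}
\begin{proof}
We may assume that the coefficients of $P$ lie in $[0,1)$, so that $0\leq P(j)<(s+1)k^s$ on $J$. The list is determined by the signs (positive, negative or zero) of the numbers $P(j)-a-e$, where $j\in J$, $a$ is an integer with $0\leq a\leq (s+1)k^s$, and $e$ is an endpoint of one of the intervals. These are $\nu=O(nk^{s+1})$ affine functions of the coefficients of $P$. An arrangement of $\nu$ hyperplanes in $\mathbb R^{s+1}$ has $O(\nu^{s+1})$ faces of all dimensions (see \cite[Section 6.1]{Mat}), and the signs are constant on each face.
\end{proof}

\heading{Residues and cells.} Let $D\in[k]$, and let $Q$ be a real number with $1\leq Q\leq\exp(k^b)$. Set
\[
h=\sqrt{k\log k},\qquad H=k^{s^2+s+1},\qquad q=k^2Q^{1/D},\qquad Q'=k^6Q^{2/D}.
\]
Let $\lambda$ be the least common multiple of the positive integers up to $k^{s^2}$ that have no prime factor larger than $h$. There are $O(h/\log k)$ primes up to $h$, and each contributes a factor of at most $k^{s^2}$ to $\lambda$. Thus $\log\lambda=O(h)$.

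By the prime number theorem, we may choose distinct primes $p_1,\dots,p_D$ in $(q,2q]$. For $z\in[Q]$ and $i\in[D]$, define integers $0\leq u_i(z)<\lambda$ and $0\leq y_i(z)<p_i$ by
\begin{equation}\label{eq:uy}
\lambda\{z/p_i\}=u_i(z)+y_i(z)/p_i.
\end{equation}
So $y_i(z)$ is the residue of $\lambda z$ modulo $p_i$. No $p_i$ divides $\lambda$, and $p_1\cdots p_D>Q$, so the residues $y_1(z),\dots,y_D(z)$ determine $z$. Let
\[
F(z)=1+\sum_{i=1}^Dy_i(z)^2.
\]
Since $F(z)\leq 4Dq^2\leq Q'$, the function $F$ maps $[Q]$ to $[Q']$.

For each $i$, we partition $\{0,\dots,p_i-1\}$ into intervals, called {\it cells}, such that any $y,y'$ in the same cell satisfy
\begin{equation}\label{eq:cell}
|y-y'|\leq \frac{\min(y,\,p_i-1-y)}{H}\leq\frac{p_i}{H}.
\end{equation}
To do so, make $0$ and $p_i-1$ singletons, group the remaining $y\leq (p_i-1)/2$ according to $\lfloor\log_{1+1/H}y\rfloor$, and group the remaining $y>(p_i-1)/2$ according to $\lfloor\log_{1+1/H}(p_i-1-y)\rfloor$. The number of cells is $O(H\log p_i)\leq k^{O(1)}$. Let $\sigma_i(z)$ be the cell containing $y_i(z)$. The {\it key} of $z$ is $(\sigma_1(z),\dots,\sigma_D(z),F(z))$.

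An $s$-progression $f$ in $[Q]$ is {\it tame} if $y_i\circ f$ is an $s$-progression for every $i\in[D]$, and {\it wild} otherwise.

\begin{claim}\label{claim:keys}
The following hold.
\begin{enumerate}
\item\label{it:count} For each $i$, as $f$ ranges over the $s$-progressions in $[Q]$, there are at most $k^{O(1)}$ sequences $\sigma_i\circ f$ and at most $e^{O(h)}$ sequences $u_i\circ f$.
\item\label{it:tame} If $f$ is a nonconstant tame $s$-progression in $[Q]$, then $F\circ f$ is a nonconstant $2s$-progression in $[Q']$.
\item\label{it:key} If $f$ is any nonconstant $s$-progression in $[Q]$, then no key occurs more than $2s$ times among the keys of $f(0),\dots,f(k-1)$.
\end{enumerate}
\end{claim}
\begin{proof}
For (\ref{it:count}), apply Lemma \ref{lem:patterns} to $\lambda f/p_i$ with the partition given by the cells, and to $f/p_i$ with the partition into $\lambda$ equal intervals.

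For the other two parts we use the following observation. Let $f$ be nonconstant, let $I\subseteq J$ have size $2s+1$, and suppose that each $y_i\circ f$ agrees on $I$ with a polynomial $Y_i$ of degree at most $s$. Then $F\circ f$ is not constant on $I$. Indeed, otherwise $\sum_iY_i^2$ is a constant polynomial, so each $Y_i$ is bounded on $\mathbb R$ and hence constant. The residues determine $f(j)$, so $f$ is constant on $I$, which is impossible as $|I|>s$. Part (\ref{it:tame}) follows at once.

For (\ref{it:key}), suppose that the key of $f(j)$ is the same for all $j$ in a set $I$ of size $2s+1$. Choose $j_0<\dots<j_s$ in $I$, use the notation of Lemma \ref{lem:interp}, and put $Y_i=\sum_ay_i(f(j_a))\Lambda_a$. For $j\in I$, the number $\Delta Y_i(j)$ is an integer, and
\[
\Delta Y_i(j)\equiv\lambda\sum_a\Delta\Lambda_a(j)f(j_a)=\lambda\Delta f(j)\equiv\Delta y_i(f(j))\pmod{p_i}.
\]
On the other hand, \eqref{eq:cell} and Lemma \ref{lem:interp} give $|Y_i(j)-y_i(f(j))|\leq(sk^s+1)p_i/H<p_i/\Delta$. Hence $Y_i$ agrees with $y_i\circ f$ on $I$, contradicting the observation.
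\end{proof}

\heading{Wild progressions.} The next lemma gives a coloring that is balanced on all wild progressions, even though $Q$ may be as large as $\exp(k^b)$. We state it for tuples, because we will need to follow several translates of a progression at once.

\begin{lem}\label{lem:dense}
Fix positive integers $W$ and $L$. There is $\gamma=\gamma(s,b,W,L)\in(0,1)$ such that, if $D\leq\gamma\sqrt{k/\log k}$, then some coloring $\chi\colon[Q]^W\to[L]$ has the following property. Whenever $f_1,\dots,f_W$ are $s$-progressions in $[Q]$ and at least one of them is wild, every color occurs between $k/(2L)$ and $2k/L$ times in the sequence $\big(\chi(f_1(j),\dots,f_W(j))\big)_{j\in J}$.
\end{lem}
\begin{proof}
The {\it label} of $(z_1,\dots,z_W)\in[Q]^W$ is the list of the pairs $(u_i(z_t),\sigma_i(z_t))$ for $t\in[W]$ and $i\in[D]$. The {\it word} of a tuple $(f_1,\dots,f_W)$ of $s$-progressions is the sequence of labels of $(f_1(j),\dots,f_W(j))$ for $j\in J$. Let $\mathcal W$ be the set of words of tuples with at least one wild member. By Claim \ref{claim:keys}(\ref{it:count}), we have $|\mathcal W|\leq e^{O(Dh)}$. Call a word in $\mathcal W$ {\it repetitive} if some label occurs in it more than $s$ times.

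\begin{claim}\label{claim:rep}
The following hold.
\begin{enumerate}
\setcounter{enumi}{3}
\item\label{it:mult} No label occurs more than $2sk/h$ times in a repetitive word.
\item\label{it:local} Each label occurs in at most $k^{O(D)}$ repetitive words.
\end{enumerate}
\end{claim}
\begin{proof}
Given a repetitive word, choose a tuple $(f_1,\dots,f_W)$ with a wild member that produces it, and positions $j_0<\dots<j_s$ that carry the same label. Let $\Delta$ be as in Lemma \ref{lem:interp}. When working with one pair $(t,i)\in[W]\times[D]$, we abbreviate
\[
f=f_t,\qquad p=p_i,\qquad u(j)=u_i(f_t(j)),\qquad y(j)=y_i(f_t(j)).
\]
For each pair, write $f/p=G+E$, where $G$ and $E$ are the polynomials of degree at most $s$ with $G(j_a)=\lfloor f(j_a)/p\rfloor$ and $E(j_a)=\{f(j_a)/p\}$ for $0\leq a\leq s$. By Lemma \ref{lem:interp}, $\Delta G\in\Z[X]$. By \eqref{eq:uy} and \eqref{eq:cell},
\begin{equation}\label{eq:close}
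\big|\{f(j)/p\}-\{f(j')/p\}\big|\leq\frac1{\lambda H}\qquad\text{if $j$ and $j'$ carry the same label.}
\end{equation}
Applying this to $j_0,\dots,j_s$ and using Lemma \ref{lem:interp}, we get
\begin{equation}\label{eq:E}
|E(j)-E(j')|\leq\frac{2sk^s}{\lambda H}\qquad\text{for all }j,j'\in J.
\end{equation}

We first show that $\lambda G\notin\Z[X]$ for some pair $(t,i)$. Suppose that $\lambda G\in\Z[X]$ for a given pair, and let $Y=p(\lambda E-u(j_0))$. By \eqref{eq:uy}, $Y(j_a)=y(j_a)$ for each $a$. These values lie in one cell, so \eqref{eq:cell} and Lemma \ref{lem:interp} give, for all $j\in J$,
\[
|Y(j)-y(j_0)|\leq\frac{sk^s}{H}\min\big(y(j_0),\,p-1-y(j_0)\big).
\]
As $sk^s\leq H$, it follows that $0\leq Y(j)\leq p-1$. Also, $Y(j)=\lambda f(j)-p(\lambda G(j)+u(j_0))$ is an integer congruent to $\lambda f(j)$ modulo $p$. Therefore $Y(j)=y(j)$ for all $j\in J$, and $y_i\circ f_t$ is an $s$-progression. This cannot happen for every pair, since some $f_t$ is wild.

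To prove (\ref{it:mult}), take a pair with $\lambda G\notin\Z[X]$, and let $\Delta'$ be the least positive integer with $\Delta'G\in\Z[X]$. Then $\Delta'$ divides $\Delta$ but not $\lambda$. Since $\Delta'\leq k^{s^2}$, the definition of $\lambda$ shows that $\Delta'$ has a prime factor $\ell>h$. We have $\ell<k$, because $\Delta$ is a product of positive integers less than $k$. The polynomial $\Delta'G$ is nonzero modulo $\ell$ by the minimality of $\Delta'$. It vanishes modulo $\ell$ at $j_0$, because $G(j_0)\in\Z$. Hence it is a nonconstant polynomial modulo $\ell$, and takes each value on at most $s$ residue classes.

If $j$ and $j'$ carry the same label, then by \eqref{eq:close} and \eqref{eq:E} the distance from $G(j)-G(j')$ to the nearest integer is at most $(1+2sk^s)/H<1/\Delta'$. As $G(j)-G(j')$ is a multiple of $1/\Delta'$, it is an integer, and so $\Delta'G(j)\equiv\Delta'G(j')\pmod\ell$. Thus a label occurs at most $s\lceil k/\ell\rceil\leq 2sk/h$ times.

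To prove (\ref{it:local}), fix a label. For each repetitive word containing it, make the choices above and record the following: a position $j^*$ at which the fixed label occurs, the number $\Delta$, and, for each pair $(t,i)$, the coefficients of $\Delta G$ modulo $\Delta$ and the sequence $\sigma_i\circ f_t$. By Claim \ref{claim:keys}(\ref{it:count}) and the bound $\Delta\leq k^{s^2}$, there are at most $k^{O(D)}$ possible records. It suffices to show that the record determines $u(j)$ for every pair and every $j\in J$. By \eqref{eq:uy},
\[
u(j)\equiv u(j^*)+\lambda\big(G(j)-G(j^*)\big)+\lambda\big(E(j)-E(j^*)\big)-\frac{y(j)-y(j^*)}{p}\pmod\lambda.
\]
The first term on the right is given by the fixed label, and the record determines the second modulo $\lambda$. The third has absolute value at most $2sk^s/H$ by \eqref{eq:E}, and the record determines the last to within $2/H$ by \eqref{eq:cell}. So if two words have the same record, their values of $u(j)$ differ modulo $\lambda$ by a real number of absolute value at most $(4sk^s+2)/H<1$. These values are integers in $\{0,\dots,\lambda-1\}$, so they are equal.
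\end{proof}

\noindent{\bf Probabilities.} Give each label an independent uniformly random color from $[L]$, and let $\chi$ color each element of $[Q]^W$ by the color of its label. For $\omega\in\mathcal W$, let $B_\omega$ be the event that some color occurs at fewer than $k/(2L)$ or more than $2k/L$ positions of $\omega$. The number of positions with a given color has mean $k/L$. It is a sum of independent random variables, one for each distinct label in $\omega$, and each is at most the multiplicity of its label. By \eqref{eq:chernoff} and Claim \ref{claim:rep}(\ref{it:mult}),
\[
\mathbb P(B_\omega)\leq\begin{cases}2Le^{-k/(8sL)}&\text{if $\omega$ is not repetitive,}\\ 2Le^{-h/(16sL)}&\text{if $\omega$ is repetitive.}\end{cases}
\]

\heading{Dependencies.} The event $B_\omega$ is determined by the colors of the at most $k$ labels in $\omega$. By the bound on $|\mathcal W|$ and Claim \ref{claim:rep}(\ref{it:local}), there is $C=C(s,b,W)\geq 1$ such that $\omega$ shares a label with at most $e^{CDh}$ words in $\mathcal W$ that are not repetitive, and with at most $ke^{CD\log k}$ that are.

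\heading{Applying the local lemma.} Take $\gamma=1/(32CsL)$. The assumption on $D$ gives $Dh\leq\gamma k$ and $D\log k\leq\gamma h$. So the probabilities of the events that share a variable with $B_\omega$ sum to at most
\[
2Le^{C\gamma k-k/(8sL)}+2Lke^{C\gamma h-h/(16sL)}\leq 2Le^{-k/(16sL)}+2Lke^{-h/(32sL)}\leq\frac14.
\]
By Lemma \ref{lem:lll}, some coloring avoids every $B_\omega$.
\end{proof}

\heading{Tame progressions in a short interval.} When $Q$ is at most $k^{ck}$ for a small constant $c$, there is a coloring that is sparse on every nonconstant progression, but is still balanced on the tame ones.

\begin{lem}\label{lem:sparse}
Fix a positive integer $L$ and $\beta\in(0,1)$, and let $c=\beta/(16s(s+1))$. If $Q\leq k^{ck}$ and $k^{2/5}\leq D\leq k^{1/2}$, then there is a coloring $\psi\colon[Q]\to\{0\}\cup[L]$ such that, for every nonconstant $s$-progression $f$ in $[Q]$,
\begin{enumerate}[label=(\alph*), ref=\alph*]
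\item\label{it:few} $\psi(f(j))\neq0$ for at most $\beta k$ values of $j\in J$, and
\item\label{it:some} if $f$ is tame, then every color in $[L]$ occurs between $k^{3/4}/(2L)$ and $2k^{3/4}/L$ times in $\psi\circ f$.
\end{enumerate}
\end{lem}
\begin{proof}
Color the keys independently, using each color in $[L]$ with probability $k^{-1/4}/L$ and the color $0$ otherwise. Let $\psi(z)$ be the color of the key of $z$.

If (\ref{it:few}) fails for $f$, then by Claim \ref{claim:keys}(\ref{it:key}) at least $\beta k/(2s)$ of the at most $k$ distinct keys along $f$ have a nonzero color. This has probability at most $2^kk^{-\beta k/(8s)}$. An $s$-progression is determined by its first $s+1$ values, so there are at most $Q^{s+1}\leq k^{\beta k/(16s)}$ choices of $f$. Hence (\ref{it:few}) holds for all $f$ with probability $1-o(1)$.

Whether (\ref{it:some}) holds for $f$ depends only on the colors along its sequence of keys. By Claim \ref{claim:keys}(\ref{it:count}) and (\ref{it:tame}), the number of such sequences for nonconstant tame $f$ is at most
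\[
k^{O(D)}(Q')^{2s+1}\leq\exp\left(O\Big(D\log k+\frac{k\log k}{D}\Big)\right)\leq\exp\big(O(k^{3/5}\log k)\big).
\]
For each of them, \eqref{eq:chernoff} and Claim \ref{claim:keys}(\ref{it:key}) bound the probability of failure by $2L\exp(-k^{3/4}/(16sL))$. Hence (\ref{it:some}) also holds for all $f$ with probability $1-o(1)$.
\end{proof}

\heading{From colorings to separated sets.} From now on, fix an integer $M\geq2$ and let $L=17^M$.

\begin{lem}\label{lem:sep}
For every coloring $\phi\colon\Z\to\{0\}\cup[L]$, there is an $M$-separated set $S\subseteq\{n:\phi(n)\neq0\}$ with the following property. Let $(n_j)_{j\in J}$ be a $k$-AP whose common difference is divisible by $M$, and let $\mu>0$. Suppose that, for each integer $t$ with $|t|<M$, every color in $[L]$ occurs between $\mu/2$ and $2\mu$ times in $(\phi(n_j+t))_{j\in J}$. Then $S$ contains at least $\mu/4$ of the $n_j$.
\end{lem}
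\begin{proof}
Let $v(n)\in\{0,\dots,M-1\}$ be the residue of $n$ modulo $M$. Call $n$ a {\it candidate} if $1\leq\phi(n)\leq17^{v(n)}$. Let $S$ consist of the candidates $n$ for which there is no candidate $n'$ with $|n-n'|<M$ and $v(n')<v(n)$. Distinct integers at distance less than $M$ have different residues, so $S$ is $M$-separated.

All the $n_j$ have the same residue $v$, and at least $17^v\mu/2$ of them are candidates. For each $v'<v$, there are two integers $t$ with $|t|<M$ for which the numbers $n_j+t$ have residue $v'$. For each such $t$, at most $2\cdot17^{v'}\mu$ of these numbers are candidates. The number of $n_j$ in $S$ is therefore at least
\[
\frac{17^v\mu}2-4\mu\sum_{v'<v}17^{v'}\geq\frac{17^v\mu}{4}\geq\frac\mu4.\qedhere
\]
\end{proof}

\heading{The induction.} Given a function $z\colon\Z\to[Q]$, say that a $k$-AP $(n_j)_{j\in J}$ of integers is {\it $(s,R)$-regular for $z$} if its common difference is divisible by $M$ and, for each integer $t$ with $|t|\leq R$, the function $j\mapsto z(n_j+t)$ is a nonconstant $s$-progression. For $m\geq 1$, let
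\[
T_m=k\log k\,\left(\frac{k}{\log k}\right)^{(m-1)/2}.
\]

\begin{lem}\label{lem:main}
For all positive integers $m$ and $s$, there is $c=c(m,s,M)\in(0,1)$ such that the following holds for all sufficiently large $k$. If $1\leq Q\leq\exp(cT_m)$ and $z\colon\Z\to[Q]$, then there are $m$ sets, each $M$-separated, whose union meets every $k$-AP that is $(s,(2m+1)M)$-regular for $z$.
\end{lem}
\begin{proof}
We use induction on $m$, for all $s$ simultaneously. Put
\[
b=m+1,\qquad R=(2m-1)M,\qquad W=2(R+M)+1.
\]
Any $c<1$ ensures that $Q\leq\exp(k^b)$. Let $\gamma=\gamma(s,b,W,L)$ be as in Lemma \ref{lem:dense}, and let $D=\lfloor\gamma\sqrt{k/\log k}\rfloor$. The function $F$ and the terms tame and wild refer to these values of $s$, $D$ and $Q$. With $\chi$ from Lemma \ref{lem:dense}, define
\[
\phi(n)=\chi\big(z(n-R-M),\,z(n-R-M+1),\,\dots,\,z(n+R+M)\big),
\]
and let $S$ be the $M$-separated set that Lemma \ref{lem:sep} gives for $\phi$.

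Let $(n_j)_{j\in J}$ be any $k$-AP that is $(s,R+2M)$-regular for $z$, and write $f_t(j)=z(n_j+t)$ for $|t|\leq R+2M$. We claim that at least one of the following holds:
\begin{enumerate}[label=(\Alph*), ref=\Alph*]
\item\label{caseA} $S$ contains at least $k/(4L)$ of the $n_j$;
\item\label{caseB} $f_t$ is tame for every $t$ with $|t|\leq R$.
\end{enumerate}
Indeed, suppose that $f_{t_0}$ is wild, where $|t_0|\leq R$. For each $t$ with $|t|<M$, we have
\[
\phi(n_j+t)=\chi\big(f_{t-R-M}(j),\dots,f_{t+R+M}(j)\big).
\]
The functions on the right are $s$-progressions, and $f_{t_0}$ is among them. So Lemma \ref{lem:dense} verifies the hypothesis of Lemma \ref{lem:sep} with $\mu=k/L$, and (\ref{caseA}) holds.

Suppose first that $m=1$, so that $R=M$ and $Q\leq k^{ck}$. Let $\beta=1/(16ML)$, and take $c$ and $\psi$ from Lemma \ref{lem:sparse}, which applies since $k^{2/5}\leq D\leq k^{1/2}$. Let $S'$ be the $M$-separated set that Lemma \ref{lem:sep} gives for $\psi\circ z$, and set
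\[
S''=S'\cup\{n\in S:\ |n-n'|\geq M\text{ for all }n'\in S'\}.
\]
This set is $M$-separated, and we check that it contains some $n_j$. In case (\ref{caseB}), Lemma \ref{lem:sparse}(\ref{it:some}) verifies the hypothesis of Lemma \ref{lem:sep} with $\mu=k^{3/4}/L$, so $S'$ contains some $n_j$. In case (\ref{caseA}), note that $n_j+t\in S'$ implies $\psi(f_t(j))\neq0$. By Lemma \ref{lem:sparse}(\ref{it:few}), at most $2M\beta k=k/(8L)$ of the $n_j$ are at distance less than $M$ from $S'$. As $S$ contains at least $k/(4L)$ of the $n_j$, one of them lies in $S''$. This proves the case $m=1$.

Now suppose that $m\geq2$. Let $c'=c(m-1,2s,M)$ and $c=\gamma c'/8$. Since $D\geq\frac\gamma2\sqrt{k/\log k}$, we have
\[
\log Q'=\frac{2\log Q}{D}+6\log k\leq\frac{c'}2T_{m-1}+6\log k\leq c'T_{m-1}.
\]
Apply the induction hypothesis to $F\circ z\colon\Z\to[Q']$, with $2s$ in place of $s$. It gives $m-1$ sets, each $M$-separated, whose union meets every $k$-AP that is $(2s,R)$-regular for $F\circ z$. In case (\ref{caseB}), the progression $(n_j)$ is such a $k$-AP by Claim \ref{claim:keys}(\ref{it:tame}). In case (\ref{caseA}), it meets $S$. So these $m-1$ sets together with $S$ have the required property.
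\end{proof}

\begin{proof}[Proof of Theorem \ref{thm1}]
Apply Lemma \ref{lem:main} with $M=r$, $m=r-1$, $s=1$ and $Q=\lfloor\exp(cT_{r-1})\rfloor$, taking $z(n)=n$ for $n\in[Q]$ and $z(n)=1$ otherwise. Let $U$ be the union of the resulting $r-1$ sets. Put $R=(2r-1)r$ and $I=\{R+1,\dots,Q-R\}$.

Given an $rk$-AP in $I$, taking every $r$th term yields a $k$-AP that is $(1,R)$-regular for $z$, and so meets $U$. Thus $I\setminus U$ contains no $rk$-AP. Any $r$ consecutive integers include at most one element of each of the $r-1$ sets, and hence an integer outside $U$. Therefore $I\setminus U$, listed in increasing order, has the $r$-gap property and at least $\lfloor(Q-2R)/r\rfloor$ terms. As $T_{r-1}=k^{r/2}(\log k)^{2-r/2}$, for large $k$ we obtain
\[
g(rk;r)>\left\lfloor\frac{Q-2R}{r}\right\rfloor\geq\exp\left(\frac c2\,k^{r/2}(\log k)^{2-r/2}\right).
\]
Since $g$ is nondecreasing in its first argument, the theorem follows on replacing $k$ by $\lfloor k/r\rfloor$.
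\end{proof}

\noindent{\bf AI usage:} The proofs and text of this paper were produced by an AI model. They have not been formally verified.

\begin{thebibliography}{99}

\bibitem{AlSp} N. Alon and J. H. Spencer, {\it The Probabilistic Method}, 4th ed., Wiley, 2016.

\bibitem{AZ} N. Alon and A. Zaks, Progressions in sequences of nearly consecutive integers, {\it J. Combin. Theory Ser. A} {\bf 84} (1998), 99--109.

\bibitem{Behrend} F. A. Behrend, On sets of integers which contain no three terms in arithmetical progression, {\it Proc. Nat. Acad. Sci. U.S.A.} {\bf 32} (1946), 331--332.

\bibitem{BH} T. C. Brown and D. R. Hare, Arithmetic progressions in sequences with bounded gaps, {\it J. Combin. Theory Ser. A} {\bf 77} (1997), 222--227.

\bibitem{FH} J. Fox and Z. Hunter, Three-color van der Waerden numbers grow super-exponentially, arXiv:2606.02541 (2026).

\bibitem{FS} J. Fox and C. Schildkraut, On nearly consecutive sequences without long arithmetic progressions, arXiv:2608.20533 (2026).

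\bibitem{Mat} J. Matou\v{s}ek, {\it Lectures on Discrete Geometry}, Springer, 2002.

\bibitem{Nathanson} M. B. Nathanson, Arithmetic progressions contained in sequences with bounded gaps, {\it Canad. Math. Bull.} {\bf 23} (1980), 491--493.

\bibitem{OAI} OpenAI, Quantitative superexponential bounds for van der Waerden numbers, preprint dated 23 September 2026, \url{https://github.com/openai/math}.

\bibitem{Rabung} J. R. Rabung, On applications of van der Waerden's theorem, {\it Math. Mag.} {\bf 48} (1975), 142--148.

\bibitem{Rankin} R. A. Rankin, Sets of integers containing not more than a given number of terms in arithmetical progression, {\it Proc. Roy. Soc. Edinburgh Sect. A} {\bf 65} (1961), 332--344.

\end{thebibliography}

\end{document}
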